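\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\per}{\mathrm{Per}}
\newcommand{\rk}{\operatorname{rank}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{On the symmetry of minimisers of Dirichlet eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We consider the question whether the sets which minimise the $k$'th Dirichlet
eigenvalue $\lambda_k$, among sets of given measure in $\R^m$, have any
symmetry. We answer it for $m\ge k(k+1)/2$: there is a minimiser which is
invariant under all isometries fixing an affine subspace of dimension
$k(k+1)/2-1$. If $m>k(k+1)/2$ then, up to a null set, every component of every
open minimiser has such a symmetry, and so does every minimiser under a perimeter
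constraint. We also prove a symmetrisation inequality for higher eigenvalues. If
$m\ge k^2$ then any set can be replaced by one of the same measure which is
symmetric about a subspace of dimension $k^2-1$, without increasing any of
$\lambda_1,\dots,\lambda_k$.
\end{abstract}

\noindent Mathematics Subject Classification (2020): 49Q10; 35P15; 35B06.

\medskip
\noindent\textbf{Keywords}: Dirichlet eigenvalues, shape optimisation, symmetry.

\section{Introduction}\label{sec1}

Let $m\ge2$. For an open, or more generally quasi-open, set $\Omega\subset\R^m$
with Lebesgue measure $0<|\Omega|<\infty$ we write
$\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots$ for the eigenvalues of the
Dirichlet Laplacian. We refer to \cite{HP} for quasi-open sets and their Sobolev
spaces. This paper concerns the shape of the minimisers of
\begin{equation}\label{e1}
\inf\{\lambda_k(\Omega):\Omega\ \textup{quasi-open in}\ \R^m,\ |\Omega|\le1\}.
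\end{equation}
The infimum over open sets is the same, since a quasi-open set is contained in
open sets of arbitrarily close measure.

By the inequalities of Faber--Krahn and Krahn--Szeg\"o, the minimiser is a ball
for $k=1$ and a pair of equal balls for $k=2$. Bucur \cite{B} proved that
\eqref{e1} has a minimiser for every $k$, and that every minimiser is bounded.
Mazzoleni and Pratelli \cite{MP} proved that if $\Phi:\R^k\to\R$ is lower
semicontinuous and non-decreasing in each variable then
\begin{equation}\label{e2}
\inf\{\Phi(\lambda_1(\Omega),\dots,\lambda_k(\Omega)):
\Omega\ \textup{quasi-open in}\ \R^m,\ |\Omega|=1\}
\end{equation}
has a bounded minimiser.

The problem of finding the symmetries of the minimisers of \eqref{e1} for
$k\ge3$ is raised in Chapter 5 of \cite{H}. Schwarz and Steiner symmetrisation do
not apply, as they can increase $\lambda_k$ when $k\ge2$. Nor is symmetry expected
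for all pairs $(m,k)$. Most of the planar shapes computed in \cite{O,AF} are
symmetric, but the one found in \cite{AF} for $k=13$ is not. We are not aware of
any symmetry theorem for \eqref{e1} with $k\ge3$. We show below that symmetry does
occur once $m$ is large compared with $k$, and that it then involves all but a
bounded number of the coordinates.

Let $A\ne\R^m$ be an affine subspace of dimension $r$. The isometries of $\R^m$
which fix each point of $A$ form a copy of $O(m-r)$. A set or function invariant
under this group is called \emph{symmetric about $A$}.

\begin{theorem}\label{the1}
Let $k\ge1$ and $r=k(k+1)/2-1$.
\begin{enumerate}
\item[i.] If $m\ge r+1$ then \eqref{e1} has a minimiser which is symmetric about
an affine subspace of dimension $r$.
\item[ii.] If $m\ge r+2$, and if $\Omega$ is an open minimiser of \eqref{e1},
then each component of $\Omega$ is, up to a null set, symmetric about an affine
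subspace of dimension $r$.
\end{enumerate}
\end{theorem}

For example, $\lambda_3$ has an $O(m-5)$-invariant minimiser for every $m\ge6$,
and $\lambda_4$ has an $O(m-9)$-invariant minimiser for every $m\ge10$. In general
\eqref{e1} reduces to a problem for sets described by $k(k+1)/2$ variables,
however large $m$ is. In ii.\ the subspace is allowed to depend on the component,
since components can be moved independently. The null set is needed because
closed sets of capacity zero can be removed from a minimiser.

Part i.\ is the case $l=0$ of the following inequality, which applies to
arbitrary sets.

\begin{theorem}\label{the2}
Let $0\le l<k$, and suppose that
\begin{equation}\label{e3}
m\ge N:=\frac{k(k+1)}2+\frac{l(l+1)}2.
\end{equation}
For every quasi-open $\Omega\subset\R^m$ with $0<|\Omega|<\infty$ there is a
bounded quasi-open set $\Omega^\sharp$, symmetric about an affine subspace of
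dimension $N-1$, such that
\begin{equation*}
|\Omega^\sharp|=|\Omega|,\qquad
\lambda_j(\Omega^\sharp)\le\lambda_j(\Omega),\quad j\in\{1,\dots,l\}\cup\{k\}.
\end{equation*}
\end{theorem}

For $k=1$ the subspace is a point, and the assertion is contained in the
Faber--Krahn inequality. For $k=2$ the case of two equal balls shows that a point
no longer suffices. Taking $l=k-1$, so that $N=k^2$, we obtain the following.

\begin{corollary}\label{cor3}
Let $m\ge k^2$.
\begin{enumerate}
\item[i.] Every quasi-open set of finite positive measure can be replaced by one
of the same measure which is symmetric about an affine subspace of dimension
$k^2-1$, without increasing any of $\lambda_1,\dots,\lambda_k$.
\item[ii.] If $\Phi$ is lower semicontinuous and non-decreasing in each variable
then \eqref{e2} has a minimiser with this symmetry.
\end{enumerate}
\end{corollary}

Next consider the problem with a constraint on the De Giorgi perimeter,
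\begin{equation}\label{e4}
\inf\{\lambda_k(\Omega):\Omega\ \textup{open in}\ \R^m,\ |\Omega|<\infty,\
\per(\Omega)\le1\}.
\end{equation}
De Philippis and Velichkov \cite{DV} proved that \eqref{e4} has a minimiser, and
that every minimiser agrees up to a null set with a bounded connected one.

\begin{theorem}\label{the4}
Let $r=k(k+1)/2-1$ and $m\ge r+2$. Then every minimiser of \eqref{e4} is, up to a
null set, symmetric about an affine subspace of dimension $r$.
\end{theorem}

These results do not settle the symmetry question for all $(m,k)$. They say
nothing when $m<k(k+1)/2$, and in particular nothing about $k\ge3$ in dimensions
two and three. We do not know whether the quadratic growth of $r$ is necessary.
We also do not address the existence of open minimisers of \eqref{e1}, which is
not needed for Theorem \ref{the1}(i), Theorem \ref{the2} or Corollary \ref{cor3}.

The proofs start from a known device: cut a minimiser by a hyperplane which
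bisects finitely many integrals, reflect one half, and repeat in orthogonal
directions. For soap bubble clusters this is due to White and Hutchings
\cite{Hu}. For integral functionals it is due to Lopes \cite{L} and Mari\c{s}
\cite{M}. The closest result is that of \cite{M}: for a class of translation
invariant problems with $p$ integral constraints, all of whose minimisers are
$C^1$, every minimiser is symmetric about a subspace of dimension $p-1$. Our count
of dimensions is the same, with $p=k(k+1)/2$.

That theorem does not apply to \eqref{e1}. Eigenfunctions extended by zero are
not $C^1$. The reflections of $k$ independent functions may be dependent. Most
importantly, the eigenvalues below $\lambda_k$ are not being minimised, so the
reflected eigenfunctions need not satisfy any equation across the hyperplane. We
deal with the last point by passing to a minimiser which has as many eigenvalues
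as possible strictly below $\lambda_k$. For such a minimiser the reflected top
eigenfunctions are again eigenfunctions. We then show that they alone determine
the set. No regularity of the boundary is used in these arguments.

Section \ref{sec2} contains the reflection argument and the proof of Theorem
\ref{the2}. Theorems \ref{the1} and \ref{the4} are proved in Sections \ref{sec3}
and \ref{sec4}. The version of the ham sandwich theorem that we need is proved in
the Appendix.

\section{Proof of Theorem \ref{the2}}\label{sec2}

All functions are real valued, and $\|\cdot\|$ is the norm of $L^2(\R^m)$. For
$\lambda>0$ and $u,v\in H^1(\R^m)$ we put
\begin{equation*}
q_\lambda(u,v)=\nabla u\cdot\nabla v-\lambda uv,\qquad
Q_\lambda(u,v)=\int_{\R^m}q_\lambda(u,v),\qquad Q_\lambda(u)=Q_\lambda(u,u).
\end{equation*}
Let $X$ be a closed subspace of $H^1(\R^m)$ which is compactly embedded in $L^2$.
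We write $\lambda_j(X)$ for the min-max values of the Rayleigh quotient on $X$,
with $\lambda_j(X)=\infty$ if $j>\dim X$. An eigenfunction of $X$ with eigenvalue
$\lambda$ is an element $u\in X$ with $Q_\lambda(u,v)=0$ for all $v\in X$. We use
this for finite dimensional spaces, for $H_0^1(\Omega)$, and for
\begin{equation*}
X(S)=\{u\in H^1(\R^m):u=0\ \textup{a.e. on}\ \R^m\setminus S\},
\end{equation*}
where $S$ is measurable and $|S|<\infty$.

\begin{lemma}\label{lem5}
If $\lambda_k(X(S))<\infty$ then there is a quasi-open set $\Omega_S$ with
$|\Omega_S|\le|S|$ and $\lambda_j(\Omega_S)\le\lambda_j(X(S))$ for $j\le k$. It is
bounded if $S$ is, and it is invariant under every isometry which preserves $S$ up
to a null set.
\end{lemma}

\begin{proof}
Let $(\phi_i)$ be an orthonormal basis of the sum of the eigenspaces of $X(S)$
with eigenvalues at most $\lambda_k(X(S))$. The function
$w=(\sum_i\phi_i^2)^{1/2}\in H^1(\R^m)$ does not depend on the basis. Hence it is
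invariant almost everywhere under the isometries in question. Let $\tilde w(x)$ be
the upper limit of the averages of $w$ over balls centred at $x$, as the radius
tends to $0$. This is a quasi-continuous representative of $w$, and it is
invariant at every point. Put $\Omega_S=\{\tilde w>0\}$. Since $|\phi_i|\le w$ we
have $\phi_i\in H^1_0(\Omega_S)$, and the assertions follow.
\end{proof}

Suppose that $\dim V=k$ and $Q_\lambda\le0$ on $V$. Since the form is
semidefinite,
\begin{equation*}
R(V)=\{u\in V:Q_\lambda(u)=0\}
\end{equation*}
is a subspace, and $Q_\lambda$ is negative definite on any complement of it. We
put $\rk V=k-\dim R(V)$. The value of $\lambda$ will be clear from the context.

\begin{lemma}\label{lem6}
Let $\lambda=\lambda_k(X)<\infty$, and let $\nu\le k-1$ be the number of
eigenvalues of $X$ strictly below $\lambda$. Let $V\subset X$ have dimension $k$,
with $Q_\lambda\le0$ on $V$. Then $R(V)$ contains a subspace of dimension $k-\nu$
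which consists of eigenfunctions of $X$ with eigenvalue $\lambda$. If
$\rk V\ge\nu$ then this subspace is all of $R(V)$.
\end{lemma}

\begin{proof}
The elements of $V$ orthogonal to the first $\nu$ eigenfunctions form a subspace
of dimension at least $k-\nu$. Such an element satisfies $Q_\lambda(u)\ge0$, with
equality only if it is an eigenfunction with eigenvalue $\lambda$. Equality holds
because $u\in V$. The last assertion follows by comparing dimensions.
\end{proof}

Let $\Pi$ be an open half-space, and let $\Pi'$ be the opposite open half-space.
The \emph{fold} $F=F_\Pi$ is the map which is the identity on $\overline\Pi$ and
the reflection in $\partial\Pi$ on $\Pi'$. If $u,v\in H^1(\R^m)$ then
$u\circ F,v\circ F\in H^1(\R^m)$, and
\begin{equation}\label{e5}
\|u\circ F\|^2=2\int_\Pi u^2,\qquad
Q_\lambda(u\circ F,v\circ F)=2\int_\Pi q_\lambda(u,v).
\end{equation}
Also $|F^{-1}(S)|=2|S\cap\Pi|$, and composition with $F$ maps $X(S)$ into
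$X(F^{-1}(S))$. A fold commutes with the reflection in any hyperplane
perpendicular to $\partial\Pi$. It therefore preserves evenness with respect to
such a hyperplane.

\begin{lemma}\label{lem7}
Let $U\subset V\subset H^1(\R^m)$ be subspaces of dimensions $l$ and $k$, and let
$N$ be as in \eqref{e3}. Let $\lambda>0$, let $\mu$ be a non-zero finite positive
Borel measure, and let $Y\subset\R^m$ be a linear subspace with $\dim Y\ge N$. Then
there are a half-space $\Pi$ with normal in $Y$ and a number $c\ge0$ such that
\begin{gather}
\max\{\mu(\Pi),\mu(\Pi')\}\le\tfrac12\mu(\R^m),\label{e6}\\
\|u\circ F_\Pi\|=\|u\|,\quad u\in U,\label{e7}\\
Q_\lambda(u\circ F_\Pi)=Q_\lambda(u)-c\|u\|^2,\quad u\in V.\label{e8}
\end{gather}
If $c=0$ then $\Pi'$ has the same properties.
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_k$ be an orthonormal basis of $V$ whose first $l$ elements span
$U$, and put $q_{ij}=q_\lambda(u_i,u_j)$. Consider the $N-1$ integrable functions
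\begin{equation*}
q_{ij}\quad(i<j\le k),\qquad q_{ii}-q_{kk}\quad(i<k),\qquad
u_iu_j\quad(i\le j\le l).
\end{equation*}
By Lemma \ref{lem10} there is a half-space with normal in $Y$ which satisfies
\eqref{e6} and bisects the integral of each of them. This gives \eqref{e7}. It also
gives
\begin{equation*}
\int_\Pi q_{ij}-\int_{\Pi'}q_{ij}=-c\,\delta_{ij}
\end{equation*}
for some $c\in\R$. Interchanging $\Pi$ and $\Pi'$ changes the sign of $c$, so we
may take $c\ge0$. Now \eqref{e8} follows from \eqref{e5}.
\end{proof}

The next lemma turns reflections into rotations. Write
$x=(x',y)\in\R^{m-n}\times\R^n$, and put $\Pi_\omega=\{y\cdot\omega>0\}$ for a unit
vector $\omega\in\R^n$.

\begin{lemma}\label{lem8}
Let $n\ge2$, $\lambda>0$ and $u\in H^1(\R^m)$. Suppose that
\begin{equation}\label{e9}
\int_{\Pi_\omega}q_\lambda(u,\eta u)=0
\end{equation}
for all $\omega$ and all $\eta\in C_c^\infty(\R^m)$. Then
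\begin{equation}\label{e10}
(y_i\partial_{y_j}-y_j\partial_{y_i})u=0\quad\textup{a.e.},\qquad 1\le i<j\le n,
\end{equation}
and $u$ is symmetric about $\{y=0\}$.
\end{lemma}

\begin{proof}
Let $(\rho,\theta)$ be polar coordinates in the $(y_i,y_j)$-plane. Apply
\eqref{e9} to the half-space $\{\cos(\theta-t)>0\}$, multiply by $\sin t$, and
integrate over $0<t<2\pi$. Since
$\int_{\theta-\pi/2}^{\theta+\pi/2}\sin t\,dt=2\sin\theta$ we find that
\begin{equation}\label{e11}
\int_{\R^m}\sin\theta\;q_\lambda(u,\eta u)=0.
\end{equation}
Adding \eqref{e9} for $\omega$ and $-\omega$ gives $Q_\lambda(u,\eta u)=0$. If
$\eta$ is supported in $\{\rho>0\}$ we may replace $\eta$ by $\eta\sin\theta$ in
this identity. Subtracting \eqref{e11} gives
\begin{equation*}
\int_{\R^m}\eta\,\rho^{-2}\cos\theta\;u\,\partial_\theta u=0.
\end{equation*}
Hence $u\,\partial_\theta u=0$ a.e. As $\nabla u=0$ a.e.\ on $\{u=0\}$ we obtain
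\eqref{e10}. The vector fields in \eqref{e10} generate $SO(n)$, which is transitive
on spheres for $n\ge2$. So $u$ is a function of $(x',|y|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the2}]
By scaling we assume that $|\Omega|=1$. Put $J=\{1,\dots,l\}\cup\{k\}$ and
$n=m-N+1\ge1$.

\medskip
\emph{Step 1: choice of an extremal set.}
Let $C=\sum_{j\in J}\lambda_j(\Omega)$. Define $\Phi(t)=\sum_{j\in J}t_j$ if
$t_j\le\lambda_j(\Omega)$ for all $j\in J$, and $\Phi(t)=C+\sum_{j\in J}t_j$
otherwise. This function is lower semicontinuous and non-decreasing, so
\eqref{e2} has a bounded minimiser $\Omega_0$ by \cite{MP}. Comparison with
$\Omega$ shows that
\begin{equation*}
a_j:=\lambda_j(\Omega_0)\le\lambda_j(\Omega),\quad j\in J.
\end{equation*}
Call a bounded measurable set $S$ \emph{extremal} if $|S|\le1$ and
$\lambda_j(X(S))\le a_j$ for all $j\in J$. The set $\Omega_0$ is extremal. Every
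extremal set satisfies
\begin{equation}\label{e12}
|S|=1,\qquad\lambda_j(X(S))=a_j,\quad j\in J.
\end{equation}
Otherwise the set $\Omega_S$ of Lemma \ref{lem5}, dilated to have measure $1$,
would give a smaller value of $\Phi$ than $\Omega_0$.

Put $\lambda=a_k$. For extremal $S$ let $\nu(S)\le k-1$ be the number of
eigenvalues of $X(S)$ strictly below $\lambda$. Choose an extremal set $S_0$ for
which this number takes its largest value $\nu_0$. Let $U_0$, $Z_0$ and $V_0$ be
the spans of the first $l$, $\nu_0$ and $k$ members of an orthonormal sequence of
eigenfunctions of $X(S_0)$.

\medskip
\emph{Step 2: reflection symmetry.}
Let $0<\epsilon<1$, so that $Q_{\lambda+\epsilon}$ is negative definite on $V_0$.
Apply Lemma \ref{lem7} to $U_0\subset V_0$, to the form $Q_{\lambda+\epsilon}$, and
to Lebesgue measure restricted to $S_0$. Call the resulting fold $F_1$. Then
$|F_1^{-1}(S_0)|=1$. By \eqref{e8} the map $u\mapsto u\circ F_1$ is injective on
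$V_0$, and $Q_{\lambda+\epsilon}$ is negative definite on its image.

We can therefore repeat the construction with the folded set and spaces. Each
time we take for $Y$ the orthogonal complement of the previous normals. This can
be done $n$ times, since $m-(n-1)=N$. We obtain folds in mutually perpendicular
hyperplanes whose composition $G_\epsilon=F_1\circ\cdots\circ F_n$ satisfies
$|G_\epsilon^{-1}(S_0)|=1$ and
\begin{equation}\label{e13}
\|u\circ G_\epsilon\|=\|u\|\quad(u\in U_0),\qquad
Q_{\lambda+\epsilon}(u\circ G_\epsilon)\le Q_{\lambda+\epsilon}(u)\quad(u\in V_0).
\end{equation}

A hyperplane which bisects a subset of $\{|x|<L\}$ meets this ball, so the folded
set lies in $\{|x|<3L\}$. Hence the sets $G_\epsilon^{-1}(S_0)$ lie in a fixed
ball, and all the hyperplanes meet that ball. Along a sequence $\epsilon\to0$ the
half-spaces converge. Let $G$ be the composition of the limiting folds. Then
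$f\circ G_\epsilon\to f\circ G$ in $L^2$ for every $f\in L^2(\R^m)$. Indeed, this is
clear for continuous $f$ of compact support, and
$\|f\circ G_\epsilon\|\le2^{n/2}\|f\|$. In particular the indicator functions of
$G_\epsilon^{-1}(S_0)$ converge to that of the bounded set $S=G^{-1}(S_0)$, and
$|S|=1$.

Choose an orthonormal basis of the $k$-dimensional space $V_0\circ G_\epsilon$.
Its members are bounded in $H^1$ and supported in a fixed ball. Along a
subsequence they converge, weakly in $H^1$ and strongly in $L^2$, to an
orthonormal basis of a $k$-dimensional space $V\subset X(S)$. By lower
semicontinuity $Q_\lambda\le0$ on $V$. The set $S$ and all elements of $V$ are even
with respect to the $n$ limiting hyperplanes. Moreover $V\supset V_0\circ G$, and
\eqref{e13} gives
\begin{equation*}
\|u\circ G\|=\|u\|\quad(u\in U_0),\qquad
Q_\lambda(u\circ G)\le Q_\lambda(u)\quad(u\in V_0).
\end{equation*}
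So $U=U_0\circ G$ has dimension $l$, and composition with $G$ does not increase
the Rayleigh quotient on $U_0$. Also $Z_0\circ G$ has dimension $\nu_0$, and
$Q_\lambda$ is negative definite on it. Therefore
\begin{equation}\label{e14}
\lambda_j(U)\le a_j\quad(j\le l),\qquad\rk V\ge\nu_0.
\end{equation}
In particular $S$ is extremal. Choose coordinates in which the limiting
hyperplanes are $\{y_i=0\}$, $i=1,\dots,n$. Their intersection $A=\{y=0\}$ has
dimension $N-1$.

We claim that $S$ is symmetric about $A$ up to a null set. The theorem follows
from this with $\Omega^\sharp=\Omega_S$. Indeed $\Omega_S$ has the required
symmetry and eigenvalue bounds by Lemma \ref{lem5}. It is extremal, and so has
measure $1$ by \eqref{e12}. For $n=1$ the claim has already been proved, so let
$n\ge2$.

\medskip
\emph{Step 3: the elements of $E=U+R(V)$ are symmetric about $A$.}
Let $F$ be the fold onto any $\Pi_\omega$, and put $S'=F^{-1}(S)$. The isometry
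$(x',y)\mapsto(x',-y)$ interchanges $\Pi_\omega$ and $\Pi_\omega'$, and it preserves
$S$ and each element of $V$. Hence $|S'|=1$, and by \eqref{e5} composition with $F$
preserves both the $L^2$ inner product and the Dirichlet form on $V$. So $S'$ is
extremal, and
\begin{equation*}
\rk(V\circ F)=\rk V\ge\nu_0\ge\nu(S').
\end{equation*}
By \eqref{e12} and Lemma \ref{lem6}, $u\circ F$ is an eigenfunction of $X(S')$ with
eigenvalue $\lambda$ for every $u\in R(V)$.

Next let $u_1,\dots,u_l$ be an orthonormal basis of $U$ which diagonalises the
Dirichlet form, in increasing order of Rayleigh quotient. By \eqref{e12} and
\eqref{e14},
\begin{equation*}
a_j=\lambda_j(X(S'))\le\lambda_j(U\circ F)=\lambda_j(U)\le a_j,\quad j\le l.
\end{equation*}
Thus the orthonormal functions $u_j\circ F$ have Rayleigh quotients
$\lambda_j(X(S'))$. By the variational principle and induction on $j$, they are
eigenfunctions of $X(S')$ with eigenvalues $a_j$.

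Let $u$ be an element of $R(V)$ or one of the $u_j$. Test the equation for
$u\circ F$ with $(\eta u)\circ F\in X(S')$. By \eqref{e5} this gives \eqref{e9},
with the eigenvalue $\lambda$ or $a_j$ respectively. Since $\omega$ was arbitrary,
$u$ is symmetric about $A$ by Lemma \ref{lem8}.

\medskip
\emph{Step 4: $E$ determines $S$.}
Let $S_E\subset S$ be the set on which some member of a fixed basis of $E$ is
non-zero. By Step 3 it suffices to show that $|S\setminus S_E|=0$. Write
$V=E\oplus W$. If $W=\{0\}$ then $S_E$ is extremal, and so $|S_E|=1=|S|$.

Now let $W\ne\{0\}$. Since $R(V)\ne\{0\}$ by Lemma \ref{lem6}, we have $k\ge2$, and
hence $m\ge3$. Suppose that $|S\setminus S_E|>0$, and let $x_0$ be a point of
density of this set. For $\delta>0$ put
\begin{equation*}
\eta_\delta(x)=\min\{1,(|x-x_0|/\delta-1)_+\},\qquad
L_\delta(e+w)=e+\eta_\delta w\quad(e\in E,\ w\in W).
\end{equation*}
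By Hardy's inequality $\eta_\delta w\to w$ in $H^1$ as $\delta\to0$. Let $V_-$ be a
complement of $R(V)$ in $V$. For small $\delta$ we then have
$Q_\lambda(L_\delta v)<0$ for all non-zero $v\in V_-$.

By \eqref{e14} and Lemma \ref{lem6}, every $u\in R(V)$ is an eigenfunction of
$X(S)$ with eigenvalue $\lambda$. Since $L_\delta u=u$ and $L_\delta v\in X(S)$,
\begin{equation*}
Q_\lambda(L_\delta(u+v))=Q_\lambda(L_\delta v),\qquad u\in R(V),\ v\in V_-.
\end{equation*}
It follows that $L_\delta$ is injective and that $Q_\lambda\le0$ on $L_\delta V$.
Also $U\subset L_\delta V$. All elements of $L_\delta V$ vanish a.e.\ outside the
set
\begin{equation*}
S_E\cup\{x\in S:|x-x_0|\ge\delta\}.
\end{equation*}
This set is therefore extremal. But its measure is less than $1$, which
contradicts \eqref{e12}.
\end{proof}

\section{Proof of Theorem \ref{the1}}\label{sec3}

Part i.\ follows by applying Theorem \ref{the2} with $l=0$ to a minimiser of
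\eqref{e1}. For part ii.\ the symmetry has to be transferred back to the given
minimiser. We do this by keeping track of its top eigenfunctions through all the
folds. The argument also covers the perimeter, so we give it for a general
constraint.

Let $T$ be a function with values in $[0,\infty]$ on the open sets of finite
measure. We assume that for each non-empty $D$ with $T(D)<\infty$ there is a
non-zero positive Borel measure $\mu_D$ such that
\begin{enumerate}
\item[(a)] $T(D)=\mu_D(\R^m)$;
\item[(b)] $T(F_\Pi^{-1}(D))=2\mu_D(\Pi)$ for every open half-space $\Pi$;
\item[(c)] $\mu_D$ is invariant under the isometries which preserve $D$.
\end{enumerate}
Lebesgue measure has these properties, with $d\mu_D=1_D\,dx$. Note that if $D$ is
open and $F$ is a fold then $F^{-1}(D)$ is open. Composition with $F$ maps
$H^1_0(D)$ into $H^1_0(F^{-1}(D))$, because it takes test functions to Lipschitz
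functions with compact support in $F^{-1}(D)$.

\begin{lemma}\label{lem9}
Let $T$ satisfy (a)--(c), let $N=k(k+1)/2$, and let $m\ge N+1$. If $\Omega$ is a
connected minimiser of
\begin{equation}\label{e15}
\inf\{\lambda_k(D):D\ \textup{open in}\ \R^m,\ |D|<\infty,\ T(D)\le1\},
\end{equation}
then, up to a null set, $\Omega$ is symmetric about an affine subspace of
dimension $N-1$.
\end{lemma}

\begin{proof}
Let $\lambda=\lambda_k(\Omega)$, and let $\mathcal E\subset H^1_0(\Omega)$ be the
corresponding eigenspace. Consider pairs $(G,V)$, where $G$ is the identity or a
finite composition of folds, and $V$ is a $k$-dimensional subspace of $H^1_0(D)$
with $D=G^{-1}(\Omega)$. Call such a pair \emph{admissible} if
\begin{equation*}
T(D)\le1,\qquad Q_\lambda\le0\ \textup{on}\ V,\qquad R(V)\subset\mathcal E\circ G.
\end{equation*}
In that case $\lambda_k(D)=\lambda$, by minimality of $\Omega$. The identity and
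the span of the first $k$ eigenfunctions of $\Omega$ form an admissible pair. Call
an admissible pair \emph{maximal} if $\rk V$ is as large as possible.

We make two observations. First, every non-empty open set contains a ball on which
$G$ agrees with an isometry. The elements of $\mathcal E$ are real analytic on the
connected set $\Omega$. Hence for any admissible pair
\begin{equation}\label{e16}
\textup{no non-zero element of $R(V)$ vanishes on a non-empty open subset of $D$.}
\end{equation}
Second, for a maximal pair
\begin{equation}\label{e17}
R(V)\ne\{0\},\ \textup{and $R(V)$ consists of eigenfunctions of $H^1_0(D)$.}
\end{equation}
To see this, let $\nu$ be the number of eigenvalues of $D$ strictly below
$\lambda$, and let $E\subset R(V)$ be the subspace given by Lemma \ref{lem6}. Let
$V'$ be spanned by $E$ and the first $\nu$ eigenfunctions of $D$. Then $R(V')=E$, so
$(G,V')$ is admissible and has rank $\nu$. Maximality gives $\rk V\ge\nu$, and
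\eqref{e17} follows from Lemma \ref{lem6}.

Let $(G,V)$ be maximal. Apply Lemma \ref{lem7} with $l=0$ and $\mu=\mu_D$, and
write $F=F_\Pi$. By (a), (b) and \eqref{e6} we have $T(F^{-1}(D))\le1$. If $c>0$
then \eqref{e8} gives $\lambda_k(F^{-1}(D))<\lambda$, which is impossible. So
$c=0$. Replacing $\Pi$ by $\Pi'$ if necessary, we may assume that
$D\cap\Pi\ne\emptyset$.

If $v\in V$ and $v\circ F=0$ then $v\in R(V)$ by \eqref{e8}, and $v$ vanishes on
$D\cap\Pi$. So $v=0$ by \eqref{e16}. Hence $\dim(V\circ F)=k$ and
$R(V\circ F)=R(V)\circ F$. This shows that $(G\circ F,V\circ F)$ is again maximal.

We repeat this in $n=m-N+1\ge2$ mutually perpendicular hyperplanes. In suitable
coordinates we obtain a maximal pair, again called $(G,V)$, for which $D$ and all
elements of $V$ are invariant under $(x',y)\mapsto(x',-y)$. Let $F$ now be the fold
onto any $\Pi_\omega$. By (c) we have $\mu_D(\Pi_\omega)=\mu_D(\Pi_\omega')$, and so
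$T(F^{-1}(D))\le1$. By \eqref{e5}, composition with $F$ preserves $\|\cdot\|$ and
$Q_\lambda$ on $V$. Thus $(G\circ F,V\circ F)$ is maximal too.

Fix a non-zero $v=u\circ G\in R(V)$, where $u\in\mathcal E$. By \eqref{e17},
$v\circ F$ is an eigenfunction of $H_0^1(F^{-1}(D))$ with eigenvalue $\lambda$.
Testing with $(\eta v)\circ F$ shows that $v$ satisfies \eqref{e9} for every
$\omega$. Hence $v$ satisfies \eqref{e10}.

Finally choose a ball in $D$ on which $G$ agrees with an isometry $I$. The function
$u\circ I$ satisfies \eqref{e10} on this ball. By analyticity it does so on the
connected set $I^{-1}(\Omega)$. Its gradient vanishes a.e.\ outside that set, so
\eqref{e10} holds a.e.\ on $\R^m$, and $u\circ I$ is symmetric about $\{y=0\}$. The
zero set of $u$ in $\Omega$ has measure zero. Therefore $\Omega$ agrees up to a
null set with $\{u\ne0\}$, which is symmetric about $I(\{y=0\})$.
\end{proof}

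\begin{proof}[Proof of Theorem \ref{the1}(ii)]
We use the fact that the components of a minimiser are themselves minimisers. This
goes back to Wolf and Keller \cite{WK}; see also Section 2 of \cite{BI}. We recall
the argument.

Let $\Omega$ be an open minimiser of \eqref{e1}. It is bounded by \cite{B}. By
scaling, no open set of measure less than $1$ has $k$'th eigenvalue at most
$\lambda_k(\Omega)$. Choose the first $k$ eigenfunctions so that each is supported
in a single component. Let $\Omega_1$ be a component, and suppose that it carries
$j\le k$ of them. Then $j\ge1$, for otherwise $\Omega_1$ could be removed.

Suppose that $\Omega_1$ does not minimise $|D|^{2/m}\lambda_j(D)$ among open sets
$D$. By exhaustion and scaling there is a bounded open set $D$ with
$\lambda_j(D)=\lambda_j(\Omega_1)$ and $|D|<|\Omega_1|$. Replace $\Omega_1$ by a
translate of $D$ which is disjoint from $\Omega$. This decreases the measure
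without increasing $\lambda_k$, which is impossible.

So a dilate of $\Omega_1$ is a connected minimiser of \eqref{e15}, with $j$ in place
of $k$ and with $T$ equal to Lebesgue measure. Since $m\ge j(j+1)/2+1$, Lemma
\ref{lem9} applies. Up to a null set, $\Omega_1$ is symmetric about an affine
subspace of dimension $j(j+1)/2-1\le r$. It is then symmetric about any
$r$-dimensional affine subspace which contains this one.
\end{proof}

\section{Proof of Theorem \ref{the4}}\label{sec4}

We verify (a)--(c) for $T=\per$. Let $D$ be a non-empty open set of finite measure
and finite perimeter, and let $\mu_D$ be the total variation measure of
$\nabla1_D$. It is non-zero because $1_D$ is not a.e.\ constant. Properties (a) and
(c) are immediate.

The indicator function of $F_\Pi^{-1}(D)$ is $1_D\circ F_\Pi$. It has variation
$\mu_D(\Pi)$ in each of $\Pi$ and $\Pi'$. Its two traces on $\partial\Pi$ agree, so
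its gradient gives no mass to $\partial\Pi$ (see Chapter 3 of \cite{AFP}). This
proves (b).

By the result of \cite{DV} quoted in Section \ref{sec1}, any minimiser of
\eqref{e4} agrees up to a null set with a connected minimiser. Lemma \ref{lem9}
applies to the latter, and Theorem \ref{the4} follows. \qed

\section{Appendix}\label{sec5}

The following is a form of the ham sandwich theorem of Stone and Tukey \cite{ST}.
We include the proof because the functions may change sign and the measure may
charge hyperplanes.

\begin{lemma}\label{lem10}
Let $\mu$ be a non-zero finite positive Borel measure on $\R^m$, let
$f_1,\dots,f_{N-1}\in L^1(\R^m)$, and let $Y\subset\R^m$ be a linear subspace with
$\dim Y\ge N$. Then there is an open half-space $\Pi$ with normal in $Y$ such that
\eqref{e6} holds and $\int_\Pi f_i=\int_{\Pi'}f_i$ for all $i$.
\end{lemma}

\begin{proof}
We may assume that $\dim Y=N$. Let $f_N^\delta\in L^1(\R^m)$ be the convolution of
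$\mu$ with a probability density supported in $\{|x|<\delta\}$, and put
$f^\delta_i=f_i$ for $i<N$. The map
\begin{equation*}
(e,t)\mapsto\left(\int_{\R^m}\operatorname{sign}(x\cdot e-t)\,
f_i^\delta(x)\,dx\right)_{i=1}^N
\end{equation*}
from the unit sphere of $Y\times\R$ to $\R^N$ is odd. It is continuous by dominated
convergence. By the Borsuk--Ulam theorem it has a zero. At this zero $e\ne0$, since
$\int f^\delta_N>0$. So there is a half-space
$\Pi_\delta=\{x\cdot e_\delta>t_\delta\}$, with $e_\delta\in Y$ and $|e_\delta|=1$,
which bisects all $N$ integrals.

Fix a ball which carries more than half of $\mu$. Each $\partial\Pi_\delta$ passes
within distance $\delta$ of it, so $t_\delta$ stays bounded as $\delta\to0$. Along a
subsequence $(e_\delta,t_\delta)$ converges, and the limit defines a half-space
$\Pi$. By dominated convergence $\Pi$ bisects the integrals of
$f_1,\dots,f_{N-1}$.

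If $K\subset\Pi$ is compact then its $\delta$-neighbourhood lies in $\Pi_\delta$
for all small $\delta$ in the subsequence. Hence
$\mu(K)\le\int_{\Pi_\delta}f_N^\delta=\mu(\R^m)/2$. This gives
$\mu(\Pi)\le\mu(\R^m)/2$, and the same argument applies to $\Pi'$.
\end{proof}

\end{document}
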